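\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=400pt,marginratio=1:1]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\renewcommand\O{\mathcal O}
\newcommand\PP{\mathbb P}
\newcommand\cC{\mathcal C}
\newcommand\cK{\mathcal K}
\newcommand\oV{\overline V}
\newcommand\wt{\widetilde}
\renewcommand\div{\operatorname{div}}
\newcommand\Hilb{\operatorname{Hilb}}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\vol{\operatorname{vol}}

\begin{document}
\title[Connectedness of Severi varieties]{Connectedness of Severi varieties\\ on arbitrary surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a sufficiently ample line bundle of degree $d$ on any smooth complex projective surface. We prove that the closure of the Severi variety of genus $g$ curves in $|L|$ is connected once $g\ge cd$, for an explicit constant $c$ depending only on the polarised surface. Since the arithmetic genus grows quadratically in the powers of an ample bundle, this covers all but a vanishing proportion of the possible genera.

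More strongly, the Severi variety has connected intersection with every irreducible subvariety of $|L|$ of codimension at most $g-cd$. In this form the order of the bound is optimal, and connectedness cannot be improved to irreducibility.

The proof alternates a smoothing construction with a bend-and-break theorem for the geometric genus.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $S$ be a smooth complex projective surface and $L$ a line bundle on it. Curves in $|L|$ have arithmetic genus $p_a(L)=1+\frac12(L^2+K_S.L)$. The \emph{Severi variety}
$$
V_g(L)\subset|L|
$$
is the set of integral nodal curves of geometric genus $g$. We write $\oV_g(L)$ for its closure.

When the number of nodes is small compared with the ampleness of $L$, the degree of $\oV_g(L)$ is a universal polynomial in the Chern numbers of $(S,L)$ \cite{Tz,KST}. Kool and Thomas \cite{KT1,KT2} showed that the \emph{virtual} counts of curves in linear subsystems of $|L|$ stay universal however many nodes there are. This paper asks whether anything universal can then be said about the \emph{actual} loci of curves.

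The classical question about these loci is Severi's: are they irreducible? Harris \cite{Ha} proved that they are for $\PP^2$, but in general they are not. They can be reducible on abelian surfaces \cite{Zah}, and can have components of unexpected dimension on surfaces in $\PP^3$ \cite{CC}. The positive results for wider classes of surfaces, such as \cite{Ke,CD}, need the number of nodes to be a small fraction of $p_a(L)$. The work closest to ours is that of Bruno and Lelli-Chiesa \cite{BLC} on the primitive class of a general K3 surface. By degenerating the surface they show that $\oV_g(L)$ is connected for $g\ge1$ and irreducible for $g\ge4$.

We show that connectedness holds on every surface. Fix a very ample divisor $H$ and set $\deg D:=H.D$. Fix also an integer $a$ such that
\begin{equation}\label{a}
\begin{gathered}
(a-4)H\pm K_S\text{ are nef},\qquad a\ge2-\chi(\O_S),\\
H^1(\O_S(2aH)\otimes I_\xi)=0\text{ for all subschemes }\xi\subset S\text{ of length}\le3.
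\end{gathered}
\end{equation}
Any large $a$ will do, and we may take $a=4$ if $K_S$ is numerically trivial.

\begin{theorem}\label{main}
Suppose that $L-2aH$ is nef, and set $d=\deg L$. Let $Z\subset|L|$ be an irreducible closed subvariety of codimension $m\ge0$. If
$$
m+33\,ad\ \le\ g\ \le\ p_a(L),
$$
then $\oV_g(L)\cap Z$ is nonempty and connected. In particular $\oV_g(L)$ is connected for $33\,ad\le g\le p_a(L)$.

The same holds for the closure of the set of all integral curves of geometric genus $g$ in $|L|$, with arbitrary singularities.
\end{theorem}

Nothing is assumed about the Kodaira dimension, fundamental group or Picard number of $S$, and neither $S$ nor $Z$ need be general. For $L=nH$ the arithmetic genus is asymptotic to $n^2H^2/2$, and only $O(n)$ values of $g$ are left out.

The components of $\oV_g(L)$ have dimension between $g-2ad$ and $g+ad$. This can be of the order of the square root of $\dim|L|$, so there is no reason on dimension grounds for any two of them to meet. In fact they are joined up in codimension $O(d)$.

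\begin{corollary}\label{cor}
If $L-2aH$ is nef and $33\,ad\le g\le p_a(L)$, then $\oV_g(L)$ remains connected after the removal of any closed subset of dimension less than $g-33\,ad$.
\end{corollary}

The proof has two ingredients. To state the first, we extend the geometric genus additively to all effective divisors by
\begin{equation}\label{gamma}
\gamma\Big(\sum n_iC_i\Big):=\sum n_i\big(g(C_i)-1\big),
\end{equation}
where the $C_i$ are integral of geometric genus $g(C_i)$. It drops by a definite amount in any large complete family.

\begin{theorem}\label{break}
Let $L$ be any line bundle of degree $d>0$, and let $Y\subset|L|$ be an irreducible closed subvariety on which $\gamma\le h$. Then $Y$ contains a divisor $D$ with
$$
\gamma(D)\ \le\ h-\tfrac13(\dim Y-2d).
$$
\end{theorem}

This is proved in Section \ref{s:break}. It gives no control over $D$, which may be reducible, nonreduced and very singular. The second ingredient, in Section \ref{s:smooth}, makes such control unnecessary. Fix a smooth curve $A\in|2aH|$. Then \emph{every} $D\in|L|$ containing $A$ is a limit of unobstructed nodal curves of genus at most $\gamma(D)+ad+1$.

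In Section \ref{s:conn} we use the two in turn. Smoothing raises the genus by $O(d)$ and supplies a large family. Inside that family we split off another copy of $A$, and then win back the genus by Theorem \ref{break}. Wherever we start, we arrive in one and the same linear subspace of $\oV_g(L)$. Section \ref{s:sharp} shows in what sense the result is sharp, and says what it leaves open.

Several of the tools are borrowed. The cutting argument in Lemma \ref{diaz} is an adaptation of the one used by Diaz \cite{Di} for complete subvarieties of $M_g$; see also \cite{CR}. Killing obstructions by attaching curves at many points comes from \cite{KMM,GHS}. Lemma \ref{move} is the argument of Zariski \cite{Zar} and Arbarello--Cornalba \cite{AC}. The idea of reaching an unobstructed situation by adding a fixed positive curve $A$, and the Hodge index estimate in Proposition \ref{absorb}(ii), are taken from \cite[Sections 2 and 5]{KT2}.

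\section{Lowering the genus in a complete family}\label{s:break}

In this section $L$ is any line bundle of degree $d>0$, and $\beta=c_1(L)$. The function $\gamma$ of \eqref{gamma} is additive and satisfies $\gamma(D)\ge-\deg D$. We study it using stable maps.

Let $\tau$ be a finite list of pairs $(g_j,\beta_j)$, where the $\beta_j$ are nonzero effective classes with sum $\beta$. Set
$$
M_\tau:=\prod_j\overline M_{g_j}(S,\beta_j),\qquad\gamma(\tau):=\sum_j(g_j-1).
$$
This is a proper Deligne--Mumford stack. We regard its points as stable maps $f\colon C\to S$ whose domain may be disconnected, with no connected component contracted and with $-\chi(\O_C)=\gamma(\tau)$. Taking the cycle $f_*[C]$ defines a morphism $\div$ from $M_\tau$, with its reduced structure, to the Hilbert scheme $\Hilb_\beta(S)$ of divisors \cite{KM}.

Let $C$ have $e$ nodes. For each irreducible component $v$, let $g_v$ be the genus of its normalisation and $n_v$ the number of preimages of nodes on that normalisation. Then $2e=\sum n_v$ and $\gamma(\tau)=\sum_v(g_v-1)+e$. Write $\sum'$ for a sum over the contracted components and $\sum''$ for a sum over the others. We define the \emph{loss} of $f$ to be
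$$
\ell(f):=\gamma(\tau)-{\sum}''(g_v-1)={\sum}'\Big(g_v-1+\frac{n_v}2\Big)+{\sum}''\,\frac{n_v}2\,.
$$
It is nonnegative by stability, and the second expression rearranges to
\begin{equation}\label{three}
3\ell(f)=e+{\sum}'(3g_v-3+n_v)+{\sum}''n_v.
\end{equation}
If $v$ covers an integral curve $C'$ with degree $k$, then $g_v-1\ge k(g(C')-1)$ by Riemann--Hurwitz. Therefore
\begin{equation}\label{loss}
\gamma(\div f)\le\gamma(\tau)-\ell(f).
\end{equation}

Conversely, $D=\sum n_iC_i$ is the image of the disjoint union of $n_i$ copies of the normalisation of each $C_i$, and for this map $\gamma(\tau)=\gamma(D)$. So
\begin{equation}\label{U}
U_h:=\{D\in|L|:\gamma(D)\le h\}=|L|\cap\bigcup_{\gamma(\tau)\le h}\div(M_\tau).
\end{equation}
The union is finite, so $U_h$ is closed.

\begin{lemma}\label{diaz}
A complete substack of $\overline M_g(S,\beta)$ consisting of maps with smooth domain has dimension at most $2d$, where $d=\deg\beta>0$.
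\end{lemma}

\begin{proof}
Passing to a finite cover of a component, we have a normal projective variety $T$, a smooth family of connected curves $\cC\to T$, and a map $f\colon\cC\to S$. Each isomorphism class of maps occurs finitely often. We cut $T$ down in two steps.
\medskip

$\bullet$ First we find an irreducible closed $T_1\subset T$ of codimension $\le d+1$ over which the image curve is constant. Pick a smooth connected $H_0\in|H|$. The section of $f_t^*\O(H)$ defining $H_0$ is zero if it vanishes at $d+1$ distinct points. So the set of $t$ with $f_t(C_t)=H_0$ is locally defined by $d+1$ equations. If it is nonempty, let $T_1$ be one of its components.

Otherwise $f^*H_0$ is finite and flat of degree $d$ over $T$, and pushing it forward to $H_0$ gives a morphism $T\to\Sym^dH_0$. Let $T_1$ be a component of a nonempty fibre. For any irreducible curve $B\subset T_1$, the divisor $f^*H_0$ on the surface $\cC_B$ is mapped by $f$ to a finite set. Thus $(f^*H)^2=0$ on $\cC_B$, and $f(\cC_B)$ is an irreducible curve. Any two points of $T_1$ lie on such a $B$, so $f_t(C_t)$ is independent of $t\in T_1$.
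\medskip

$\bullet$ After normalising $T_1$ we have a family of covers $C_t\to\Gamma$ of a fixed smooth curve, of some degree $k\le d$. Fix $x\in\Gamma$. Let $n$ be the least number of distinct points in the fibre over $x$, as $t$ ranges over $T_1$. Let $T_2$ be a component of the closed set where this minimum is attained.

After a finite base change the fibre over $x$ is a sum of $k$ sections. Near a point of $T_2$ they fall into $n$ clusters, and the minimum is attained exactly where the sections in each cluster coincide. This is $k-n$ equations, so $T_2$ has codimension $\le d-1$ in $T_1$.

Over $T_2$ the branch divisor contains $x$ with constant multiplicity $k-n$. The rest of it defines a morphism from $T_2$ to a symmetric power of the affine curve $\Gamma\setminus\{x\}$, which must be constant. There are only finitely many covers of $\Gamma$ with given degree and branch locus. So $T_2$ is a point, and $\dim T\le(d+1)+(d-1)$.
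\end{proof}

Now let $Y\subset U_h$ be irreducible and closed. By \eqref{U} it lies in $\div(M_\tau)$ for some $\tau$ with $\gamma(\tau)\le h$. Choose an irreducible component $X$ of $\div^{-1}(Y)\subset M_\tau$ which dominates $Y$.

Let $e$ be the greatest number of nodes on the domain of a map in $X$, and let $T$ be a component of the locus in $X$ with $e$ nodes. That locus is closed, and is locally defined by the vanishing of the $e$ smoothing parameters of the nodes. So $T$ is complete and
$$
\dim T\ \ge\ \dim Y-e.
$$
The dual graph, with its genera and degrees, is constant along $T$. After a finite cover we may label the components. Normalising the noncontracted ones then gives a map
$$
T\longrightarrow{\prod}''\ \overline M_{g_v}(S,\beta_v).
$$
Its image in each factor is complete and consists of maps with smooth domain. By Lemma \ref{diaz} the whole image has dimension at most $\sum''2\deg\beta_v=2d$.

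A point of a fibre is determined, up to finitely many choices, by the moduli of the pointed contracted components and the positions of the nodes on the others. So the fibres have dimension at most $\sum'(3g_v-3+n_v)+\sum''n_v$. Adding up and using \eqref{three}, we find that any $f\in T$ satisfies
$$
\dim Y\ \le\ 2d+3\ell(f).
$$
By \eqref{loss}, the divisor $D=\div f\in Y$ has $\gamma(D)\le h-\frac13(\dim Y-2d)$. This proves Theorem \ref{break}.

\section{Smoothing with an auxiliary curve}\label{s:smooth}

We use two standard facts about a reduced curve germ $\{s=0\}$ at a point $x\in S$. Let $\delta_x$ be its $\delta$-invariant and $\mathfrak a_x\subset\O_{S,x}$ its adjoint ideal, the preimage of the conductor. This has colength $\delta_x$.
\begin{itemize}
\item The base of the miniversal deformation is smooth, with tangent space $\O_{S,x}/(s,\partial s)$. In it the $\delta$-constant locus has pure codimension $\delta_x$, and its tangent cone is supported on $\mathfrak a_x/(s,\partial s)$ \cite[Section 4]{DH}.
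\item A $\delta$-constant family over a normal base has a simultaneous normalisation, obtained by normalising its total space \cite{Te,CL}.
\end{itemize}
Now let $E\subset S$ be a reduced curve with equation $s_E$, and let $T$ be a set of nodes of $E$. Write $\Theta_T$ for the germ at $E$ of the set of curves in $|E|$ which are $\delta$-constant deformations near each singular point \emph{not} in $T$. The first fact gives
\begin{equation}\label{lower}
\operatorname{codim}\Theta\le\sum_{x\notin T}\delta_x\quad\text{for each component }\Theta\text{ of }\Theta_T,
\end{equation}
and, set-theoretically,
\begin{equation}\label{cone}
\text{the tangent cone of }\Theta_T\text{ lies in }H^0\Big(\O_S(E)\otimes\prod_{x\notin T}\mathfrak a_x\Big)\Big/\langle s_E\rangle.
\end{equation}

Let $\nu\colon E_T\to E$ normalise all singular points other than those in $T$, and put $N_{E_T}:=\omega_{E_T}\otimes\nu^*K_S^{-1}$. The trace map embeds $\nu_*N_{E_T}$ in $\omega_E\otimes K_S^{-1}=\O_E(E)$. For a finite subscheme $\xi\subset E_T$, let $F(E_T,\xi)\subset\O_S(E)$ be the preimage of $\nu_*(I_\xi N_{E_T})$. Thus
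\begin{equation}\label{F}
0\longrightarrow\O_S\longrightarrow F(E_T,\xi)\longrightarrow\nu_*(I_\xi N_{E_T})\longrightarrow0,
\end{equation}
and $F(E_T,\emptyset)$ is the sheaf appearing in \eqref{cone}. We call $E_T$ \emph{free} if
$$
H^1(F(E_T,\xi))=0\quad\text{for all }\xi\subset E_T\text{ of length}\le3.
$$
A \emph{free curve} is an integral curve in $S$ whose normalisation is free.

Freeness is an open condition in a flat family of such partial normalisations. Indeed by \eqref{F} the sheaves $F$ form a flat family over the relative Hilbert scheme of at most 3 points. That is proper over the base, so semicontinuity applies.

\begin{lemma}\label{move}
Let $D$ be a free curve and $C$ any integral curve. Then $D$ is a limit in $|D|$ of free nodal curves of the same geometric genus which meet $C$ transversally, at smooth points of both.
\end{lemma}

\begin{proof}
Consider the locus of integral curves in $|D|$ of the same genus as $D$. Let $V$ be the normalisation of a component through $D$. It carries a family of normalisations $\cC\to V$ with a map $f\colon\cC\to S$. Replace $V$ by a dense open subset which is smooth, embeds in $|D|$ and consists of free curves.

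Fix a member of $V$, with equation $s$ and normalisation $\wt D$. By \eqref{lower}, \eqref{cone} and the vanishing of $H^1$, the tangent space to $V$ is all of $H^0(F(\wt D,\emptyset))/\langle s\rangle$. By freeness it surjects onto $H^0(N_{\wt D}|_\xi)$ whenever $\xi$ has length $\le3$. Differentiating the identity $s\circ f=0$ shows that the section of $N_{\wt D}$ given by a tangent vector $v$ is
$$
\pm\,dz\otimes\big(df(\partial_z)\wedge df(\tilde v)\big),
$$
where $z$ is a coordinate on $\wt D$ and $\tilde v$ is a local lift of $v$ to $\cC$.

These sections have no common zero, so $f|_{\wt D}$ is an immersion with normal bundle $N_{\wt D}$. It follows that for $k\le3$ the evaluation map $\cC^{k,\circ}\to S^k$ is a submersion, where $\cC^{k,\circ}$ is the space of $k$ distinct ordered points in a fibre of $\cC\to V$.

Therefore the loci of triple points, of double points lying on $C$, and of points mapping to singular points of $C$ all have dimension $<\dim V$. The loci of double points and of points mapping to smooth points of $C$ are smooth of dimension $\dim V$. They are thus \'etale over a general point of $V$, which is the required transversality.
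\end{proof}

\begin{lemma}\label{glue}
Let $D$ be a free curve and $C$ an integral curve. Suppose they meet transversally, at smooth points of both, and that $D.C\ge a\deg C$. Then $D+C$ is a limit in $|D+C|$ of free curves with
$$
\gamma=\gamma(D)+\gamma(C)+a\deg C.
$$
\end{lemma}

\begin{proof}
Set $E=D+C$ and choose a set $T\subset D\cap C$ of $t=a\deg C$ points. By \eqref{a},
\begin{equation}\label{t}
t-K_S.C\ \ge\ 4.
\end{equation}
The curve $E_T$ consists of the normalisations $\wt D$ and $\wt C$ glued along $T$, so
$$
0\longrightarrow N_{\wt D}\longrightarrow N_{E_T}\longrightarrow N_{\wt C}(T)\longrightarrow0.
$$
The first map is compatible with $s_C\colon\O_D(D)\hookrightarrow\O_E(E)$. Let $\xi\subset E_T$ have length $\le3$. Then $I_\xi N_{E_T}$ is an extension of $N_{\wt C}(T-\xi_2)$ by $N_{\wt D}(-\xi_1)$, for effective divisors $\xi_1,\xi_2$ of degree $\le3$. Taking preimages in $\O_S(E)$ gives
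$$
0\longrightarrow F(\wt D,\xi_1)\stackrel{s_C}{\longrightarrow}F(E_T,\xi)\longrightarrow\nu_*N_{\wt C}(T-\xi_2)\longrightarrow0.
$$
The first term has no $H^1$ because $D$ is free. Nor does the last, since by \eqref{t} the line bundle has degree $>2g(C)-2$. So $E_T$ is free. The same argument shows that $H^1(F(E_{T\setminus\{x\}},\emptyset))=0$ for each $x\in T$.

Set $\delta=\sum_{y\notin T}\delta_y$. By this last vanishing and \eqref{cone}, each $\Theta_{T\setminus\{x\}}$ has codimension $\ge\delta+1$ in $|E|$. But $\Theta_T$ has codimension $\le\delta$ by \eqref{lower}. So there is an arc in $\Theta_T$ through $E$ which smooths every node in $T$.

Normalise the total space of the family over this arc. The result is a flat family with central fibre $E_T$, whose other fibres are the normalisations of the nearby curves. Since $E_T$ is connected and free, these curves are integral and free. They have $\gamma=-\chi(\O_{E_T})=\gamma(D)+\gamma(C)+t$.
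\end{proof}

Call an effective divisor $E$ \emph{smoothable} if it is a limit in $|E|$ of free curves with $\gamma\le\gamma(E)+a\deg E$. From now on we fix a smooth connected curve
$$
A\in|2aH|.
$$
It is free by \eqref{a}, and so smoothable.

\begin{corollary}\label{sm}
Let $E$ be smoothable.
\begin{enumerate}
\item[(i)] $E$ is nef.
\item[(ii)] If $C$ is integral and $E.C\ge a\deg C$, then $E+C$ is smoothable.
\item[(iii)] $|E|$ contains a smooth connected curve, and $E\in\oV_g(\O_S(E))$ whenever $\gamma(E)+a\deg E<g\le p_a(E)$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Lemma \ref{move} we may take the free curves converging to $E$ to be nodal and transverse to any given integral curve $C$. This gives (i). Applying Lemma \ref{glue} to each of them gives (ii). The nodes of a free nodal curve impose independent conditions on $|E|$, so any subset of them can be smoothed while the rest are kept. This gives (iii).
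\end{proof}

Notice that in (ii) the curve $C$ may already be a component of $E$. This is how nonreduced divisors get smoothed although only reduced curves are ever deformed.

\subsection{The smoothable part of a divisor}
Repeating (ii) may not exhaust a given divisor, but it leaves little behind.

\begin{proposition}\label{absorb}
Any effective divisor $B\ge A$ can be written $B=E+\Gamma$, with $E\ge A$ smoothable and $\Gamma\ge0$, in such a way that
\begin{enumerate}
\item[(i)] every component $C$ of $\Gamma$ has $C^2<0$;
\item[(ii)] $\Gamma=0$ if $B-2aH$ is nef;
\item[(iii)] $\gamma(B')\le p_a(E)+2a\deg B$ for every $B'\in|B|$.
\end{enumerate}
\end{proposition}

\begin{proof}
Start from $E=A$ and add components of $B-E$ one at a time, for as long as Corollary \ref{sm}(ii) applies. When the process stops,
\begin{equation}\label{stop}
E.C<a\deg C\quad\text{for every component }C\text{ of }\Gamma.
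\end{equation}
On the other hand, since $E\ge A$,
\begin{equation}\label{nef}
E.P\ge2a\deg P\quad\text{for every nef }\mathbb Q\text{-divisor }P.
\end{equation}
An integral curve with $C^2\ge0$ is nef, so (i) follows.
\medskip

For (ii), $B$ is ample and the Hodge index theorem gives $E^2\le(B.E)^2/B^2$. Hence
$$
E.\Gamma=B.E-E^2\ \ge\ \frac{(B.E)(B.\Gamma)}{B.E+B.\Gamma}\ \ge\ \frac12\min(B.E,\,B.\Gamma).
$$
Now $B.\Gamma\ge2a\deg\Gamma$ by hypothesis, and $B.E\ge2a\deg B\ge2a\deg\Gamma$ by \eqref{nef}. So $E.\Gamma\ge a\deg\Gamma$, which contradicts \eqref{stop} unless $\Gamma=0$.
\medskip

For (iii), let $P$ be the positive part of the Zariski decomposition of $B$. It is the largest nef $\mathbb Q$-divisor between $0$ and $B$ \cite{Ba}, and $P^2=\vol(B)$ \cite[Section 2.3.E]{La}. Since $E$ is nef, $0\le P-E\le\Gamma$. Set $y=E.(P-E)\ge0$. By \eqref{stop} and \eqref{nef},
$$
y\ \le\ a\deg P\ \le\ \tfrac12E.P\ =\ \tfrac12(E^2+y).
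$$
So $y\le E^2$ and $E^2>0$. The Hodge index theorem now gives
$$
\vol(B)=P^2\le\frac{(E^2+y)^2}{E^2}\le E^2+3y\le E^2+3a\deg B.
$$
Write $B'=\sum n_iC_i$ and let $Q\le B'$ be the sum of the terms with $C_i^2\ge0$. It is nef, so
$$
\sum n_iC_i^2\le Q^2=\vol(Q)\le\vol(B).
$$
By adjunction,
\begin{align*}
2\gamma(B')\le\sum n_i(C_i^2+K_S.C_i)&\le E^2+3a\deg B+K_S.B\\
&=2p_a(E)-2+3a\deg B+K_S.\Gamma.
\end{align*}
Finally $K_S.\Gamma\le a\deg B$ by \eqref{a}.
\end{proof}

\section{Connectedness}\label{s:conn}

We now prove Theorem \ref{main}. Set
$$
u:=ad,\qquad\text{so that}\quad d\le u/4\quad\text{and}\quad g-m\ge33u.
$$
Let $\Sigma$ be either of the two closed sets in the statement. Then
$$
\oV_g(L)\subset\Sigma\subset U_{g-1},
$$
because $U_{g-1}$ is closed. For $j\ge0$ define the linear subspace
$$
\Lambda_j:=\{D\in|L|:D\ge jA\}.
$$

We will need three estimates. Firstly, let $E$ be a divisor with $\deg A\le\deg E\le d$; for instance $E$ may be in the class of $L$. Then $\deg E>\deg K_S$, so $h^2(\O_S(E))=0$ and Riemann--Roch gives
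$$
\dim|E|\ge p_a(E)-K_S.E+\chi(\O_S)-2\ge p_a(E)-2u.
$$
Combining this with \eqref{lower} for $T=\emptyset$ shows that
\begin{equation}\label{dim}
\text{every component of }\oV_{g'}(\O_S(E))\text{ has dimension}\ge g'-2u.
\end{equation}
For the same reason every component of $\Sigma$ has dimension $\ge g-2u$.\footnote{The upper bound $g+u$ quoted in the Introduction follows from \eqref{cone} and \eqref{F}, since $N$ has degree at most $2g-2+u$. We do not use it.}

Secondly, restricting sections to $A$ shows that
\begin{equation}\label{codim}
\Lambda_{j+1}\text{ is cut out of }\Lambda_j\text{ by at most }A.L+1\le3u\text{ linear equations}.
\end{equation}

Thirdly, adjunction and \eqref{a} give $\gamma(C)\le2a\deg C$ when $C=A$, and also when $C$ is integral with $C^2<0$. So if $R$ is a sum of such curves and $\deg R\le d$, then
\begin{equation}\label{R}
-d\le\gamma(R)\le2u.
\end{equation}

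By Proposition \ref{absorb}(ii), every member of $\Lambda_1$ is smoothable. So Corollary \ref{sm}(iii) gives
\begin{equation}\label{K}
\cK:=\Lambda_1\cap U_{g-2u}\ \subset\ \oV_g(L)\ \subset\ \Sigma.
\end{equation}
All the components of $\Sigma\cap Z$ will be joined up inside $\cK\cap Z$.

\subsection*{Splitting off two copies of $A$}
Let $Y$ be an irreducible component of $\Sigma\cap Z$. It has dimension $\ge g-m-2u$. By \eqref{codim}, $Y\cap\Lambda_2$ has a component of dimension $\ge g-m-8u\ge25u$. Theorem \ref{break} finds in it a divisor with
$$
\gamma\ \le\ g-\tfrac13(25u-2d)\ \le\ g-8u.
$$
Therefore
\begin{equation}\label{start}
\text{every irreducible component of }\Sigma\cap Z\text{ meets }\Lambda_2\cap U_{g-8u}.
\end{equation}

This already gives nonemptiness, by descending induction on $g$. Since $\dim|L|\ge31u$, the space $\Lambda_1$ is nonempty. Its members are smoothable, so $V_{p_a(L)}(L)\ne\emptyset$ by Corollary \ref{sm}(iii). Now suppose $g\ge33u$ and $V_{g+1}(L)\neq\emptyset$. Applying \eqref{start} in genus $g+1$ with $Z=|L|$ gives a point of $\Lambda_2\cap U_{g+1-8u}$, which lies in $\oV_g(L)$ by \eqref{K}. So $\Sigma$ is nonempty. It meets $Z$ because its dimension exceeds $m$.

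\subsection*{Splitting off one more copy}
The $\Lambda_j$ are eventually empty, so there is a least $k\ge2$ with
$$
\Lambda_k\subset U_{g-2u}.
$$
It does not depend on $Z$.

\begin{lemma}\label{step}
Let $2\le j<k$ and $D\in\Lambda_j\cap U_{g-8u}\cap Z$. Then $D$ lies on an irreducible closed subvariety $Y\subset\cK\cap Z$ which meets $\Lambda_{j+1}\cap U_{g-8u}$. Moreover $\dim(Y\cap\Lambda_{j+1})\ge g-m-14u$.
\end{lemma}

\begin{proof}
Write $D=(j-1)A+B$, so that $B\ge A$. Decompose $B=E+\Gamma$ as in Proposition \ref{absorb}. Then
$$
D=R+E,\qquad R:=(j-1)A+\Gamma,
$$
and \eqref{R} applies to both $R$ and $(j-1)A$. We keep $R$ fixed and move $E$ in a Severi variety of genus $g':=g-6u$.

Since $j<k$, some member of $\Lambda_j$ has $\gamma>g-2u$. Write it as $(j-1)A+B'$ with $B'\in|B|$. Then $\gamma(B')>g-4u$ by \eqref{R}, and Proposition \ref{absorb}(iii) gives $p_a(E)>g'$. In the other direction, \eqref{R} gives
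$$
\gamma(E)+a\deg E\ \le\ \gamma(D)+d+u\ <\ g'.
$$
By Corollary \ref{sm}(iii), $E$ lies on a component $W$ of $\oV_{g'}(\O_S(E))$. By \eqref{dim}, $\dim W\ge g-8u$.

Consider the translate $R+W\subset|L|$. It lies in $\Lambda_{j-1}$, which is contained in $\Lambda_1$ because $j\ge2$. On it $\gamma\le g'+2u=g-4u$. So $R+W\subset\cK$.

Let $Y$ be a component of $(R+W)\cap Z$ through $D$. It has dimension $\ge g-m-8u$. Using \eqref{codim} twice, $Y\cap\Lambda_{j+1}$ has a component of dimension $\ge g-m-14u\ge19u$. By Theorem \ref{break} this contains a divisor with
\[
\gamma\ \le\ g-4u-\tfrac13(19u-2d)\ \le\ g-8u.\qedhere
\]
\end{proof}

\subsection*{Arriving at a linear space}
Start from \eqref{start} and apply Lemma \ref{step} for $j=2,\ldots,k-1$. This joins every irreducible component of $\Sigma\cap Z$ to a point of $\Lambda_k\cap Z$, by a chain of irreducible subvarieties of $\Sigma\cap Z$. Also $\Lambda_k\subset\cK\subset\Sigma$ by the choice of $k$. So it remains to see that $\Lambda_k\cap Z$ is connected.

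Running the same argument with $Z=|L|$ shows that $\dim\Lambda_k\ge g-14u>m$. Thus $\Lambda_k$ and $Z$ are irreducible subvarieties of the projective space $|L|$ whose dimensions add up to more than $\dim|L|$. By the theorem of Fulton and Hansen \cite{FH} their intersection is connected. This proves Theorem \ref{main}.
\medskip

For Corollary \ref{cor}, set $m=g-33u$ and suppose that removing a closed set $X$ of dimension $<m$ disconnects $\oV_g(L)$. Then $\oV_g(L)=\Sigma_1\cup\Sigma_2$, where the $\Sigma_i$ are nonempty unions of components and $\Sigma_1\cap\Sigma_2\subset X$. A general linear subspace $Z$ of codimension $m$ misses $X$, but meets both $\Sigma_i$ by \eqref{dim}. This contradicts Theorem \ref{main}.

\section{Relation to the Severi problem}\label{s:sharp}

The term linear in $d$ cannot be removed from Theorem \ref{main}. Suppose that $K_S$ is ample, and take $L=nH$ with $n\gg0$ and $g=p_a(L)-1$. Then $\oV_g(L)$ is the discriminant hypersurface, and a general line $Z$ meets it in a disconnected set. Here $m=\dim|L|-1$, so
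$$
g-m=K_S.L+2-\chi(\O_S),
$$
which grows linearly with $d$. We have made no attempt to optimise the constant $33a$.

Nor can connectedness be replaced by irreducibility, even when $g$ is about half of $p_a(L)$. The obstruction is the familiar one coming from covers, as in \cite{Zah}.

\begin{proposition}
Suppose that $S$ has a connected \'etale double cover $\pi\colon S'\to S$. Then for $n\gg0$ and $g=2p_a(nH)-1$, the variety $\oV_g(2nH)$ is connected but reducible.
\end{proposition}

\begin{proof}
Since $g$ is quadratic in $n$, Theorem \ref{main} applies and gives connectedness.

The image in $\pi_1(S)$ of the fundamental group of the normalisation is locally constant on $V_g(2nH)$, up to conjugacy. A general curve in $|\pi^*nH|$ is smooth of genus $g$ and meets its conjugate transversally. Its image in $S$ is therefore a point of $V_g(2nH)$ at which this subgroup is proper.

On the other hand $\pi_1(A)\to\pi_1(S)$ is onto, by the Lefschetz theorem. This surjectivity is inherited under the deformations of Lemmas \ref{move} and \ref{glue}, and under smoothing nodes. So the curves of $V_g(2nH)$ obtained by smoothing a member of the nonempty set $\cK$ of \eqref{K} lie on a different component.
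\end{proof}

\noindent\textbf{Remark}. The chains built in Section \ref{s:conn} pass through nonreduced divisors, where many branches of $\oV_g(L)$ may meet. So the method does not decide when $V_g(L)$ is irreducible. In particular it does not settle the conjecture that this is so for all $g\ge1$ on a very general K3 surface; see \cite{BLC}. What it proves is the connectedness predicted by that conjecture, for $L=nH$ with $n\ge8$ and $132\,nH^2\le g\le p_a(L)$, and on every K3 surface with a very ample class $H$. It says nothing about smaller $g$, and so does not contain the results of \cite{BLC} for the primitive class.

\end{document}
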